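\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[An obstruction at cone angle zero]{An obstruction to complete Calabi-Yau metrics at cone angle zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{complete Calabi-Yau metric, Tian-Yau problem, conical K\"ahler-Ricci flow.}
\subjclass[2020]{32Q25, 53C25, 53E30, 32H30.}
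\maketitle

{\bf Abstract.} In every dimension $n\geqslant3$, we find a Fano manifold and a simple normal crossing anticanonical divisor whose complement has no complete Ricci-flat K\"ahler metric dominating a smooth K\"ahler form. Within this class of metrics, which contains those of Tian-Yau and Collins-Li, this answers a question of Yau negatively. The examples have a circle action, and they admit no invariant complete Ricci-flat K\"ahler metric at all. In particular, no such metric arises from invariant twisted conical K\"ahler-Ricci flows as the cone angle goes to zero.

\section{Introduction}

Cao \cite{Cao} proved that the K\"ahler-Ricci flow on a compact K\"ahler manifold $X$ with $c_1(X)=0$ converges to a Ricci-flat metric. In the presence of a divisor $D$, the corresponding equation is the twisted conical K\"ahler-Ricci flow
\begin{equation}\label{CK}
\frac{\partial\omega_\gamma(t)}{\partial t}=-\Ric(\omega_\gamma(t))+(1-\gamma)[D]+\eta,
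\end{equation}
where $2\pi\gamma$ is the cone angle and $\eta$ is a smooth closed $(1,1)$-form. The conical flow goes back to Jeffres-Mazzeo-Rubinstein \cite{JMR}, and was developed by Chen-Wang \cite{CW}, Liu-Zhang \cite{LZ}, Wang \cite{Wang} and Shen \cite{Shen}. Extending the theorems of Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL}, Liu-Zhang-Zhang \cite{LZZ} showed that, for smooth $D$ and any $\gamma\in(0,1]$, it starts uniquely from every current with zero Lelong numbers in a K\"ahler class.

Suppose that $X$ is Fano and $D\in|-K_X|$. If $\eta$ is $\gamma$ times a K\"ahler form cohomologous to $[D]$, then \eqref{CK} preserves the K\"ahler class, and at $\gamma=0$ its stationary equation becomes $\Ric(\omega)=0$ on $X\setminus D$. Whether this equation has a complete solution is a question going back to Yau \cite{YauICM}. Tian-Yau \cite{TY} solved it when $D$ is smooth. In that case, Biquard-Guenancia \cite{BG} confirmed Donaldson's prediction \cite{Don} that the solution is a rescaled limit of conical K\"ahler-Einstein metrics as $\gamma\to0$.

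For singular $D$, and in particular for simple normal crossing $D$, the question is known as the Tian-Yau problem. Hein \cite{Hein} solved its analogue on rational elliptic surfaces. Collins-Li \cite{CL} constructed the metric when $\dim X\geqslant3$ and $D$ has two proportional components. Asymptotic models for more components were found by Collins-Tong-Yau \cite{CTY} and Collins-Firester-Tong \cite{CFT}; see \cite{CGu,Song} for further developments. In the negative direction, Gao-Yau-Zhou \cite{GYZ} treated complements of certain exceptional divisors. In dimension two, it is also classical that the periodic Gibbons-Hawking metric of Ooguri-Vafa \cite{OV} is incomplete. To our knowledge, no obstruction was known for log canonical anticanonical divisors in Fano manifolds of dimension at least three.

In this paper, we give such an obstruction. Fix $n\geqslant3$ and consider the following pairs. In each of them, $X$ is Fano, $D\in|-K_X|$, and a circle acts on $X$ preserving $D$.
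\begin{itemize}
\item[(I)] Let $Z\subset\PP^{n-1}$ be a smooth hypersurface of degree $n$ and $H$ be a hyperplane transverse to it. Let $X$ be the blow-up of $\PP^{n-1}\times\PP^1$ along $H\times\{0\}$, and $D$ be the strict transform of $\PP^{n-1}\times\{0,\infty\}+Z\times\PP^1$. This is a simple normal crossing divisor without triple points. The circle rotates $\PP^1$.
\item[(II)] Let $X=\PP^n$, with coordinates $[x:y:z_1:\cdots:z_{n-1}]$, and $D=\{G(z,xy)=0\}$. Here $G(z,v)=v^{(n+1)/2}+\sum z_i^{n+1}$ for odd $n$, and $G(z,v)=z_1v^{n/2}+\sum z_i^{n+1}$ for even $n$. This divisor is irreducible, with two log canonical singular points. The circle acts with weights $(1,-1,0,\dots,0)$.
\item[(III)] Let $X=\PP^n$, with the same action, and $D=\{z_1\cdots z_{n-1}(xy-q(z))=0\}$ for a general quadratic form $q$. This is the union of a quadric and $n-1$ hyperplanes in general position.
\end{itemize}

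\begin{thm}\label{main}
Let $\omega_X$ be a K\"ahler form on $X$.
\begin{itemize}
\item[(a)] In cases {\rm(I)} and {\rm(II)}, there is no complete Ricci-flat K\"ahler metric $\omega$ on $X\setminus D$ such that $\omega\geqslant c\,\omega_X$ for some $c>0$.
\item[(b)] In all three cases, there is no complete Ricci-flat K\"ahler metric on $X\setminus D$ which is invariant under the circle.
\end{itemize}
\end{thm}

\begin{rem}
The inequality $\omega\geqslant c\,\omega_X$ holds for conical metrics, for cusp metrics, and for the metrics of \cite{TY,CL}. Nothing is assumed about the volume form, the K\"ahler class, the curvature or an asymptotic model. By {\rm(b)}, no sequence of rescaled invariant solutions of \eqref{CK}, with arbitrary angles, twists, times and K\"ahler classes, converges as currents on $X\setminus D$ to a complete Ricci-flat K\"ahler metric.
\end{rem}

These examples belong to a general family. Let $Y$ be a connected complex manifold of dimension $n-1$, and $F\subset Y$ be a non-empty smooth divisor with defining section $f$. We consider the conic bundle
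\begin{equation}\label{U}
U=\{(p,x,y)\ |\ p\in Y,\ x\in\CC,\ y\in\mathcal O(F)_p,\ xy=f(p)\},\qquad \pi(p,x,y)=p.
\end{equation}
The group $\CC^*$ acts by $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$, with generator $\xi=x\partial_x-y\partial_y$.

We are mainly interested in the admissible pairs $(Y,F)$ of Definition \ref{adm}. Roughly speaking, $Y$ is then an affine log Calabi-Yau manifold and $Y\setminus F$ is of log general type. An admissible pair comes with a holomorphic volume form $\Omega$ on $U$, an exhaustion $\tau$ of $Y$ with logarithmic growth, and the largest number $\ell$ of polar boundary divisors of $Y$ through a point. Below, $r$ denotes the distance to a fixed point.

\begin{thm}\label{general}
Let $(Y,F)$ be admissible. Then $U$ has no complete Ricci-flat K\"ahler metric $\omega$ satisfying any one of the following conditions.
\begin{itemize}
\item[(1)] $\omega$ is invariant under the circle.
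\item[(2)] $|\xi|_\omega=o(r)$.
\item[(3)] $\omega^n$ is a constant multiple of $\Omega\wedge\bar\Omega$, and $\tau\circ\pi=o\big(r^{2n/(n-1+\ell)}\big)$.
\item[(4)] $\ell=1$, and $\omega\geqslant c\,\Phi^*\omega_{FS}$ for some $c>0$ and some finite algebraic immersion $\Phi:U\to\CC^N\subset\PP^N$.
\end{itemize}
\end{thm}

\begin{rem}
The generalized Calabi ansatz of \cite{CL,CTY} predicts the growth $r^{2n/(n+1+\ell)}$ for $\tau\circ\pi$, which is covered by {\rm(3)}. We do not know whether $U$ can carry a complete Ricci-flat K\"ahler metric violating all four conditions.
\end{rem}

The main estimate holds for arbitrary $Y$ and $F$, and needs no asymptotic assumption.

\begin{thm}\label{area}
Let $n\geqslant2$ and $\omega$ be a circle-invariant complete Ricci-flat K\"ahler metric on the manifold \eqref{U}. Assume that the action has a moment map which is bounded on the fixed locus. Then
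\begin{equation}\label{areaeq}
\frac{r^2\Vol_{2n-2}\big(\pi^{-1}(F)\cap B_r\big)}{\Vol(B_r)}=o(r)\qquad\text{as }r\to\infty.
\end{equation}
\end{thm}

\begin{rem}
The exponent is sharp. The metrics of Anderson-Kronheimer-LeBrun \cite{AKL}, with a positive constant added to the harmonic function, correspond to $Y=\CC$ and $F=\{p_j\}$ with $\sum(1+|p_j|)^{-1}<\infty$. For them, the left side of \eqref{areaeq} is essentially the number of $p_j$ in a disc of radius $r$.
\end{rem}

Our method is to compare two growth rates. We prove Theorem \ref{area} by applying Kiselman's minimum principle \cite{Kis} along the orbits. This produces a quasi-plurisubharmonic function whose Lelong number along one half of $\pi^{-1}(F)$ is given by a level of the moment map. The improvement from $O(r)$ to $o(r)$ uses the behavior of harmonic functions of linear growth, in the spirit of Cheeger-Colding-Minicozzi \cite{CCM}. A second main theorem of Carlson-Griffiths type \cite{CGr,Sakai} then shows that $\tau\circ\pi$ grows sublinearly. On the other hand, Yau's Schwarz lemma \cite{YauS} forces at least linear growth, much as in the Lichnerowicz obstruction of \cite{GMSY}. Finally, we show that each of the conditions (2), (3) and (4) makes the circle act isometrically.

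Section \ref{Pre} collects the potential theory and the definitions. Theorem \ref{area} is proved in section \ref{Area}, and the two estimates for $\tau$ in section \ref{Growth}. Section \ref{Sym} deals with metrics that are not known to be invariant. The last section contains the proofs of Theorems \ref{general} and \ref{main}.

\section{Preliminaries}\label{Pre}

We write $\Delta=\tr_\omega\dd$. For a divisor $E$ with local equation $e$, we put $[E]=\dd\log|e|^2$ and $\mu_E=\Delta\log|e|^2$. Thus $\mu_E$ is a dimensional constant times the area measure of $E$. Averages are taken with respect to $\omega^n$.

Let $(M,\omega)$ be a complete non-compact K\"ahler manifold of dimension $n$ with $\Ric(\omega)\geqslant0$. Fix $o\in M$. Write $B_r=B(o,r)$, and let $V(z,r)$ be the volume of $B(z,r)$. For a positive measure $\mu$, define
\[
N_\mu(r)=\frac{r^2\mu(B_r)}{V(o,r)},
\]
and abbreviate $N_{\mu_E}$ to $N_E$. We use the following standard results; see \cite{CY,LS,LY,HS,SC}.

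\begin{thm}\label{std}
There is a constant $C$ depending only on $n$ with the following properties.
\begin{itemize}
\item[(a)] $V(z,R)\leqslant(R/r)^{2n}V(z,r)$ for $r\leqslant R$.
\item[(b)] If $h$ is harmonic on $B_{2r}$, then $\sup_{B_r}|\nabla h|\leqslant Cr^{-1}\big(\sup_{B_{2r}}h-h(o)\big)$.
\item[(c)] If $v\geqslant0$ is subharmonic on $B_{2r}$, then $\sup_{B_r}v\leqslant C\avg_{B_{2r}}v$. If $v\geqslant0$ is superharmonic on $B_{3r}$, then $\avg_{B_{2r}}v\leqslant C\inf_{B_{2r}}v$.
\item[(d)] Let $G_r$ be the Dirichlet Green function of $B_{4r}$ and let $z\in B_{2r}$. Then
\[
G_r(z,\cdot)\geqslant\frac{r^2}{CV(o,r)}\ \text{ on }B_{2r},\qquad G_r(z,\cdot)\leqslant C\int_{d(z,\cdot)}^{8r}\frac{\rho\,d\rho}{V(z,\rho)}\ \text{ on }B_{4r}.
\]
\end{itemize}
\end{thm}

By (a), a statement of the form $N_\mu(r)=o(r^a)$ does not depend on the base point.

\begin{lem}\label{green}
Let $v\geqslant0$ on $B_{4r}$ be locally the sum of a superharmonic function and a smooth function. Assume that $\Delta v\leqslant h-\mu$, where $\mu$ is a positive measure and $h\geqslant0$ is smooth and bounded on $M$. Then for every $z\in\overline{B_r}$,
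\[
N_\mu(r)+\avg_{B_{2r}}v\leqslant Cv(z)+C\int_0^{8r}\Big(\avg_{B(z,\rho)}h\Big)\rho\,d\rho\leqslant C'\big(v(z)+r^2\sup h\big).
\]
\end{lem}
\begin{proof}
The function $v+\int G_r(\cdot,z')h(z')$ is non-negative and superharmonic, with Riesz measure at least $\mu$. Hence it dominates the Green potential of $\mu$. Now apply (c) and (d) of Theorem \ref{std}.
\end{proof}

The next lemma is the usual local form of the Schwarz lemma argument.

\begin{lem}\label{KO}
Let $b,c>0$. If $W$ is subharmonic near $\overline{B(z,\rho)}$ and $\Delta W\geqslant ce^{W/b}$ in the sense of distributions, then $e^{W(z)}\leqslant C\rho^{-2b}$, where $C$ depends only on $n$, $b$ and $c$.
\end{lem}
\begin{proof}
Let $d=d(z,\cdot)$ and $\beta=b\log\big(A\rho^2(\rho^2-d^2)^{-2}\big)$. By Laplacian comparison,
\[
\Delta\beta\leqslant C\rho^2(\rho^2-d^2)^{-2}\leqslant ce^{\beta/b}
\]
in the sense of distributions if $A$ is large. By Kato's inequality, $(W-\beta)^+$ is subharmonic. It has compact support in $B(z,\rho)$, so it vanishes.
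\end{proof}

If $\Ric(\omega)=0$ and $\alpha\not\equiv0$ is a holomorphic tensor, the Bochner formula gives
\begin{equation}\label{bochner}
\Delta|\alpha|^2=|\nabla\alpha|^2\qquad\text{and}\qquad\Delta\log|\alpha|^2\geqslant0.
\end{equation}
Moreover, the divergence $\dv\xi=\partial_i\xi^i+\xi^i\partial_i\log\det g$ of a holomorphic vector field is then holomorphic.

Next, we turn to the manifold \eqref{U}. If $(f,p')$ are local coordinates near a point of $F$, then $(x,y,p')$ are coordinates on $U$. Hence $U$ is smooth and connected, and
\[
E:=\pi^*F=E_++E_-,\qquad E_+=\{x=0\},\quad E_-=\{y=0\}.
\]
The fixed locus $\{x=y=0\}$ is a copy of $F$. We write the action as $z\mapsto e^\zeta z$, where
\[
\zeta=\tfrac s2+\sqrt{-1}\,\theta .
\]
Invariant will always mean invariant under the circle $\{s=0\}$.

We call a coordinate polydisc $P\subset Y$ \emph{small} if $F\cap P$ is empty or a coordinate hyperplane. Then $\pi^{-1}(P)$ is Stein, and it is either $P\times\CC^*$ or contractible. So every K\"ahler form has a potential on $\pi^{-1}(P)$.

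If the K\"ahler form $\bar\omega$ is invariant, we can choose an invariant potential $\bar u$, and then $\xi\bar u$ is real. A \emph{moment map} for $\bar\omega$ is a real function $m$ on $U$ which differs from $\xi\bar u$ by a constant on each $\pi^{-1}(P)$. It satisfies
\begin{equation}\label{mom}
|\partial m|^2_{\bar\omega}=|\xi|^2_{\bar\omega},\qquad\Delta_{\bar\omega}m=\dv_{\bar\omega}\xi,\qquad\frac{d}{ds}m(e^{s/2}z)=|\xi|^2_{\bar\omega}(e^{s/2}z).
\end{equation}

\begin{defi}\label{adm}
We call $(Y,F)$ admissible if $Y=\bar Y\setminus D_Y$ and $F=\bar F\cap Y$, where $\bar Y$ is a projective manifold of dimension $n-1$, $\bar F$ is a smooth divisor, and the following conditions hold.
\begin{itemize}
\item[(A1)] $D_Y+\bar F$ is reduced with simple normal crossings, and $D_Y$ is the support of an effective ample divisor $A_Y$.
\item[(A2)] $Y$ has a nowhere vanishing holomorphic $(n-1)$-form $\Omega_Y$ with at most simple poles along $D_Y$.
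\item[(A3)] $K_{\bar Y}+D_Y+\bar F$ is big.
\item[(A4)] The restriction $H^1(Y,\RR)\to H^1(F,\RR)$ is injective.
\end{itemize}
We denote by $\ell\leqslant n-1$ the largest number of components of the polar divisor of $\Omega_Y$ through a point. We fix $\tau=-\log|s_{A_Y}|^2\geqslant1$ such that $\omega_Y=\dd\tau$ extends to a K\"ahler form on $\bar Y$.
\end{defi}

By (A2), condition (A3) holds whenever $\bar F$ is big. We also write $\tau$ for $\tau\circ\pi$. The form
\[
\Omega=\frac{dx}{x}\wedge\pi^*\Omega_Y
\]
is holomorphic, nowhere vanishing and $\CC^*$-invariant on $U$, and $\iota_\xi\Omega=\pi^*\Omega_Y$. So for every K\"ahler metric,
\begin{equation}\label{xiOm}
|\pi^*\Omega_Y|=|\xi|\,|\Omega|.
\end{equation}
Since $\Omega$ is a logarithmic form on $\PP^1\times\bar Y$, it has at most simple poles on every smooth birational model of $U$.

\begin{lem}\label{ham}
If $(Y,F)$ is admissible, then every invariant K\"ahler form on $U$ has a moment map, and this map is bounded on the fixed locus.
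\end{lem}
\begin{proof}
Cover $Y$ by small polydiscs $P_i$, with invariant potentials $\bar u_i$. The functions $\xi\bar u_i-\xi\bar u_j$ are real and holomorphic, hence locally constant. As the fibers of $\pi$ are connected, they define a class in $H^1(Y,\RR)$. They vanish on the fixed locus, so this class restricts to zero on $F$. By (A4) it is zero, which gives a moment map. This map is locally constant on the fixed locus, which has finitely many components.
\end{proof}

\section{Area estimate}\label{Area}

In this section, $Y$ and $F$ are arbitrary. Let $\bar\omega$ be an invariant K\"ahler form on $U$, with a moment map $m$ such that $|m|\leqslant C_0$ on the fixed locus. Define
\begin{equation}\label{kdef}
k(z,s)=\int_0^sm(e^{s'/2}z)\,ds',\qquad\psi_c(z)=\inf_{s\in\RR}\big(k(z,s)-cs\big)\leqslant0.
\end{equation}
If $m=\xi\bar u+m_P$ on $\pi^{-1}(P)$, then
\begin{equation}\label{kloc}
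k(z,s)=\bar u(e^{s/2}z)-\bar u(z)+m_Ps.
\end{equation}
Hence
\begin{equation}\label{kprop}
\bar\omega+\dd k(\cdot,s)=(e^{s/2})^*\bar\omega\qquad\text{and}\qquad\partial_s^2k(z,s)=|\xi|^2_{\bar\omega}(e^{s/2}z).
\end{equation}

\begin{lem}\label{kis}
Let $c\in m(U)$. Then $\psi_c$ is $\bar\omega$-psh and vanishes on $\{m=c\}$. If $\pm c\geqslant C_0$, then
\begin{equation}\label{lelong}
\bar\omega+\dd\psi_c\geqslant(|c|-C_0)[E_\pm].
\end{equation}
\end{lem}
\begin{proof}
The function $k(z,\cdot)$ is convex, with slope $m(z)$ at $0$. So $\psi_c=0$ on $\{m=c\}$. On $\pi^{-1}(P)$,
\begin{equation}\label{inf}
(\bar u+\psi_c)(z)=\inf_\zeta\big(\bar u(e^\zeta z)-(c-m_P)s\big).
\end{equation}
The function under the infimum is plurisubharmonic in $(z,\zeta)$ and independent of $\operatorname{Im}\zeta$. By Kiselman's minimum principle \cite{Kis}, the infimum of such a function is plurisubharmonic or identically $-\infty$. Since $U$ is connected and $\psi_c$ is finite somewhere, $\psi_c$ is $\bar\omega$-psh.

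If $P$ meets $F$, then $m_P$ is a value of $m$ on the fixed locus, so $|m_P|\leqslant C_0$. In the coordinates $(x,y,p')$, take $\zeta=-\log|x|$ in \eqref{inf}. The point $e^\zeta z=(x/|x|,|x|y,p')$ stays in a compact set as $z$ approaches a point of $E_+$. Therefore
\[
\psi_c\leqslant(c-m_P)\log|x|^2+O(1)
\]
near that point, which gives \eqref{lelong} for $E_+$. For $E_-$, take $\zeta=\log|y|$.
\end{proof}

\begin{lem}\label{red}
Assume that $\bar\omega^n$ is $\CC^*$-invariant, that $|\xi|_{\bar\omega}\leqslant1$, and that $c$ is an interior point of $m(U)$. Then $\psi_c$ is smooth on an open set $U_c\subset U\setminus E$ of full measure, and
\[
\tr_{\bar\omega}\big(\bar\omega+\dd\psi_c\big)\geqslant(n-1)|\xi|^2_{\bar\omega}\qquad\text{on }U_c.
\]
\end{lem}
\begin{proof}
Let $U_c$ be the set of $z\in U\setminus E$ whose orbit contains a point $z_c$ with $m(z_c)=c$. By \eqref{mom} and the implicit function theorem, $U_c$ is open and $\psi_c$ is smooth on it.

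Choose $c'<c<c''$ in $m(U)$. By Lemma \ref{kis}, $\psi_{c'}(z)$ and $\psi_{c''}(z)$ are finite for almost every $z$. For such $z$, the limit of $m(e^{s/2}z)$ is at least $c''$ as $s\to+\infty$, and at most $c'$ as $s\to-\infty$. Hence $U_c$ has full measure.

Use local coordinates $(p,\zeta)$ on $U\setminus E$, so that $\xi=\partial_\zeta$. At a point $z$, the form $\bar\omega$ induces on $T_{\pi(z)}Y$ the quotient metric
\[
g^\sharp_{i\bar j}(z)=\bar u_{i\bar j}-\frac{\bar u_{is}\bar u_{s\bar j}}{\bar u_{ss}},\qquad\det g^\sharp(z)=\frac{\det g}{|\xi|^2(z)}.
\]
By assumption, $\det g$ does not depend on $\zeta$. Differentiating \eqref{inf} shows that $\bar\omega+\dd\psi_c$ at $z$ is the pull-back of $g^\sharp(z_c)$. By the arithmetic-geometric mean inequality,
\[
\tr_{\bar\omega}\big(\bar\omega+\dd\psi_c\big)(z)=\tr_{g^\sharp(z)}\,g^\sharp(z_c)\geqslant(n-1)\left(\frac{|\xi|^2(z)}{|\xi|^2(z_c)}\right)^{\frac1{n-1}}.
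\]
Since $|\xi|\leqslant1$, the right side is at least $(n-1)|\xi|^2(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
We apply the above with $\bar\omega=\omega$, and show that $N_{E_+}(r)=o(r)$. The argument for $E_-$ is the same, with the minimum of $m$ in place of its maximum.

The function $\dv\xi=\Delta m$ is real and holomorphic, hence constant. It vanishes at the fixed points, where the weights add up to zero. So $m$ is harmonic and $\omega^n$ is $\CC^*$-invariant. By the maximum principle, $m(U)$ is an open interval.

Normalize $m(o)=0$. Let $c=c(r)$ be the maximum of $m$ on $\overline{B_r}$, attained at $z_r$. By \eqref{mom} and Theorem \ref{std}(b),
\begin{equation}\label{cr}
c(r)\geqslant C^{-1}r\sup_{B_{r/2}}|\xi|.
\end{equation}
In particular $c-C_0\geqslant c/2$ for large $r$.

\emph{Case 1: $|\xi|$ is unbounded.} By Lemma \ref{kis}, the function $v=-\psi_c\geqslant0$ vanishes at $z_r$ and satisfies $\Delta v\leqslant n-\frac c2\mu_{E_+}$. Lemma \ref{green} gives
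\[
c(r)N_{E_+}(r)\leqslant Cr^2,
\]
and the claim follows from \eqref{cr}.

\emph{Case 2: $|\xi|$ is bounded.} After scaling $\omega$, we may assume that $\sup|\xi|=1$. By \eqref{kprop}, $k(z,s)\leqslant m(z)s+s^2/2$. Hence
\[
v=-\psi_c-\tfrac12(m-c)^2\geqslant0,\qquad v(z_r)=0.
\]
The measure $n+\Delta\psi_c$ is positive. Lemmas \ref{kis} and \ref{red} bound it from below on the disjoint sets $E_+$ and $U_c$, so
\[
n+\Delta\psi_c\geqslant(n-1)|\xi|^2+\tfrac c2\mu_{E_+}.
\]
Since $\Delta\frac12(m-c)^2=|\xi|^2$, we obtain
\begin{equation}\label{refined}
\Delta v\leqslant nh-\tfrac c2\mu_{E_+},\qquad h=1-|\xi|^2.
\end{equation}
By \eqref{bochner}, $h$ is superharmonic. Moreover $0\leqslant h\leqslant1$ and $\inf h=0$. For $\delta r\leqslant\rho\leqslant8r$, parts (a) and (c) of Theorem \ref{std} give
\[
\avg_{B(z_r,\rho)}h\leqslant C\delta^{-2n}\avg_{B_{10r}}h\leqslant C\delta^{-2n}\inf_{B_r}h.
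\]
Lemma \ref{green} and \eqref{refined} now yield
\[
c(r)N_{E_+}(r)\leqslant C\Big(\delta^2+\delta^{-2n}\inf_{B_r}h\Big)r^2.
\]
Letting $r\to\infty$ and then $\delta\to0$, we see that the left side is $o(r^2)$. We conclude by \eqref{cr}.
\end{proof}

\section{Growth estimates}\label{Growth}

From now on, $(Y,F)$ is admissible and $\omega$ is a complete Ricci-flat K\"ahler metric on $U$, not necessarily invariant. Put $b=n-1$.

For a possibly singular volume form $\Psi=\varrho\,|\Omega_Y\wedge\bar\Omega_Y|$ on $Y$, we write $|\pi^*\Psi|=(\varrho\circ\pi)|\pi^*\Omega_Y|^2$. For a positive $(1,1)$-form $\alpha$ on $Y$, the arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
\tr_\omega\pi^*\alpha\geqslant c\,|\pi^*\alpha^b|^{1/b}.
\end{equation}
Let $s_0$ be a defining section of $\bar F$, and $s_1,\dots,s_p$ be defining sections of the components of $D_Y$. Fix Hermitian metrics and put $t_i=-\log|s_i|^2\geqslant1$. Note that $t_i\leqslant C\tau$ for $i\geqslant1$.

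We first prove a Schwarz lemma.

\begin{lem}\label{schwarz}
There is a constant $C$ such that, if $\tau\leqslant R$ on $B(z,\rho)$, then
\[
|\pi^*\Omega_Y|^2(z)\leqslant C\,R^{b+\ell}\rho^{-2b}.
\]
\end{lem}
\begin{proof}
Let $\varphi=AR^{-1}\tau+R^{-2}\sum_{i\geqslant1}t_i^2$, where $A$ is a large constant independent of $R$. On $\{\tau\leqslant R\}\subset Y$, we have $0\leqslant\varphi\leqslant C$ and
\[
\dd\varphi\geqslant\frac1R\,\omega_Y+\frac1{R^2}\sum_{i\geqslant1}\sqrt{-1}\partial t_i\wedge\bar\partial t_i.
\]
Near a point of $\bar Y$, choose coordinates $w$ in which the polar divisor of $\Omega_Y$ is $\{w_1\cdots w_j=0\}$, where $j\leqslant\ell$. The corresponding forms $\partial t_i$ are $-dw_i/w_i+O(1)$. Since $R\geqslant1$, it follows that
\[
(\dd\varphi)^b\geqslant cR^{-(b-j)-2j}\frac{\omega_Y^b}{|w_1\cdots w_j|^2}\geqslant c'R^{-b-\ell}|\Omega_Y\wedge\bar\Omega_Y|.
\]
Set $W=\log\big(R^{-b-\ell}|\pi^*\Omega_Y|^2\big)+\varphi\circ\pi$. By \eqref{bochner} and \eqref{amgm}, $\Delta W\geqslant ce^{W/b}$ on $B(z,\rho)$. Now apply Lemma \ref{KO} on $B(z,\rho/2)$.
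\end{proof}

Next, we prove the second main theorem in the form we need.

\begin{lem}\label{smt}
Let $a>0$. If $N_E(r)=o(r^a)$, then $\sup_{B_r}\tau=o(r^a)$.
\end{lem}
\begin{proof}
We use the singular volume form of \cite{CGr,Sakai}. By (A3) and Kodaira's lemma, $K_{\bar Y}+D_Y+\bar F$ is $\mathbb Q$-linearly equivalent to the sum of an ample and an effective $\mathbb Q$-divisor. So there are a smooth volume form $dV$, a K\"ahler form $\omega_A$ and a quasi-psh function $\chi\leqslant0$ on $\bar Y$ such that
\[
\dd\log\frac{e^\chi dV}{\prod_{i\geqslant0}|s_i|^2}\geqslant\omega_A-[F]\qquad\text{on }Y.
\]
Multiply the Hermitian metrics by small constants, so that all $t_i$ are large. On $Y\setminus F$, we then have
\[
\omega_P:=\omega_A-2\sum_{i\geqslant0}\dd\log t_i\geqslant\frac12\omega_A+2\sum_{i\geqslant0}\frac{\sqrt{-1}\partial t_i\wedge\bar\partial t_i}{t_i^2}.
\]
By (A1), this implies
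\[
\omega_P^b\geqslant c\Psi,\qquad\text{where }\Psi=\frac{e^\chi dV}{\prod_{i\geqslant0}|s_i|^2t_i^2}.
\]
The function $-\log t_0$ is quasi-psh across $F$. Together with \eqref{bochner}, this gives, in the sense of distributions on $U$,
\begin{equation}\label{cg}
\Delta\log|\pi^*\Psi|\geqslant\tr_\omega\pi^*\omega_P-\mu_E\geqslant c\Delta\tau+c|\pi^*\Psi|^{1/b}-\mu_E.
\end{equation}

We may assume that $o\notin E$ and $\chi(\pi(o))>-\infty$. For $r\geqslant1$, let
\[
\lambda=-\int_{B_{4r}}G_r(\cdot,z')\,d\mu_E(z')\leqslant0,\qquad W=\log|\pi^*\Psi|+\lambda.
\]
By Theorem \ref{std}(d),
\[
|\lambda(o)|\leqslant C\int_0^{8r}N_E(\rho)\frac{d\rho}\rho=o(r^a).
\]
By \eqref{cg}, $W$ is subharmonic on $B_{4r}$ and $\Delta W\geqslant c\Delta\tau+ce^{W/b}$. By Lemma \ref{KO}, $W\leqslant C_1$ on $B_{3r}$, with $C_1$ independent of $r$. So $C_1-W+c\tau$ is superharmonic on $B_{3r}$, and it is at least $c\tau$ there. Since $\tau$ is subharmonic, Theorem \ref{std}(c) gives
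\[
\sup_{B_r}\tau\leqslant C\avg_{B_{2r}}\tau\leqslant C\big(C_1-W(o)+c\tau(o)\big)\leqslant C(1+|\lambda(o)|)=o(r^a).\qedhere
\]
\end{proof}

\section{Symmetry}\label{Sym}

In this section, we compare $\omega$ with its average $\bar\omega$ over the circle. The first step is to find a potential for $\bar\omega-\omega$ with controlled growth, by solving the Poisson equation on each orbit.

\begin{lem}\label{pot}
Assume that $|\xi|^2_\omega(e^\zeta z)\leqslant\Lambda(z)e^{|s|/4}$ for all $z$ and $\zeta$, where $\Lambda$ is locally bounded. Then there is a smooth function $w$, with zero average on every circle orbit, such that
\[
\bar\omega=\omega+\dd w\qquad\text{and}\qquad|w|+|\partial_\theta w|\leqslant C\Lambda.
\]
\end{lem}
\begin{proof}
On the cylinder $\RR\times S^1$, let $K(\zeta)=\log\big|1-e^{-|s|/2+\sqrt{-1}\theta}\big|^2$. This function is even and has zero average in $\theta$. Both $K$ and $\partial_\theta K$ are locally integrable, and they are $O(e^{-|s|/2})$ for $|s|\geqslant1$. Since $K=\log|1-e^\zeta|^2-\max(s,0)$, we have, with respect to $ds\,d\theta$,
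\[
\partial_\zeta\partial_{\bar\zeta}K=2\pi\delta(s)\delta(\theta)-\delta(s).
\]
Define
\[
w(z)=-\frac1{2\pi}\int_{\RR\times S^1}K(\zeta)\,|\xi|^2_\omega(e^\zeta z)\,ds\,d\theta.
\]
Then $w$ is continuous, has zero circle averages, and satisfies the required bounds. Moreover $|w(e^\zeta z)|\leqslant C\Lambda(z)e^{|s|/4}$, and along each orbit
\[
\xi\bar\xi w=|\xi|^2_{\bar\omega}-|\xi|^2_\omega.
\]

Let $P$ be a small polydisc, $u$ be a potential of $\omega$ on $\pi^{-1}(P)$, and $\bar u$ be its circle average. It remains to show that $H=\bar u-u-w$ is pluriharmonic.

By construction, $H$ is harmonic along the orbits and has zero circle averages. Since $\partial_s^2\bar u(e^\zeta z)\leqslant\Lambda(z)e^{|s|/4}$, we have $\bar u(e^\zeta z)=O(e^{|s|/4})$, locally uniformly in $z$. Let $\beta$ be a smooth positive $(n-1,n-1)$-form with compact support in $\pi^{-1}(P)$. The function
\[
\Theta(\zeta)=\int H(e^\zeta z)\,\dd\beta(z)
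\]
is harmonic on the cylinder and has zero average in $\theta$. As $u$ is plurisubharmonic,
\[
\Theta(\zeta)\leqslant\int(\bar u-w)(e^\zeta z)\,\dd\beta(z)\leqslant Ce^{|s|/4}.
\]
Therefore $\int|\Theta|\,d\theta\leqslant Ce^{|s|/4}$. For $j\neq0$, the $j$-th Fourier coefficient of $\Theta$ is a linear combination of $e^{\pm js/2}$, so it must vanish. Thus $\Theta\equiv0$ for every $\beta$, which means that $\dd H=0$.
\end{proof}

\begin{pro}\label{killing}
If $|\xi|_\omega=o(r)$, then $\omega$ is invariant.
\end{pro}
\begin{proof}
Integrating the first identity of \eqref{bochner} against the square of a Lipschitz cut-off function gives
\[
\avg_{B_r}|\dv\xi|^2\leqslant n\avg_{B_r}|\nabla\xi|^2\leqslant Cr^{-2}\sup_{B_{2r}}|\xi|^2\longrightarrow0.
\]
Since $\dv\xi$ is holomorphic, it vanishes by Theorem \ref{std}(c). So the circle preserves $\omega^n$.

For every $\varepsilon>0$, we have $|\xi|\leqslant\varepsilon r+C_\varepsilon$. By Gronwall's inequality,
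\[
1+r(e^\zeta z)\leqslant C(1+r(z))e^{|s|/8}.
\]
Hence Lemma \ref{pot} applies with $\Lambda=C(1+r)^2$.

Let $q=\partial_\theta w$. Then $\dd q$ is minus the Lie derivative of $\omega$ along $\partial_\theta$, which is trace free. So $q$ is harmonic, and $Q(r)=\sup_{B_r}|q|\leqslant C(1+r)^2$.

On each circle orbit, $q$ vanishes somewhere. For large $r$, a circle orbit which meets $B_r$ has length $o(r)$ and stays in $B_{2r}$. By Theorem \ref{std}(b),
\[
Q(r)\leqslant o(r)\sup_{B_{2r}}|\nabla q|\leqslant o(1)\,Q(4r).
\]
Thus $Q(r)\leqslant4^{-3j}Q(4^jr)$ for all large $r$ and all $j\geqslant1$. Letting $j\to\infty$ gives $q=0$, so $\omega$ is invariant.
\end{proof}

Condition (4) of Theorem \ref{general} will only give $|\xi|=O(r)$ at first. The next proposition handles this borderline case.

\begin{pro}\label{border}
Assume that $\omega^n$ is $\CC^*$-invariant and that $\bar\omega=\omega+\dd w$ with $|w|\leqslant C(1+r)^2$. Then $N_E(r)=o(r^2)$.
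\end{pro}
\begin{proof}
Let $m$ be the moment map of $\bar\omega$ given by Lemma \ref{ham}, and let $k$ and $\psi_c$ be as in \eqref{kdef}. Balls, averages and $\Delta$ refer to $\omega$.

We first show that $m$ is not bounded above. Suppose that it is. Put
\[
\varphi_s=w+k(\cdot,s),\qquad\omega_s=\omega+\dd\varphi_s=(e^{s/2})^*\bar\omega.
\]
Since $\det^{1/n}$ is concave and $\omega^n$ is $\CC^*$-invariant, we have $\omega_s^n\geqslant\omega^n$. For $r\geqslant1$ and $0\leqslant s\leqslant2r^2$,
\[
\varphi_s\leqslant C_1r^2\ \text{ on }B_{4r},\qquad\varphi_s(o)\geqslant w(o)+m(o)s\geqslant-C_1r^2.
\]
As $\Delta(C_1r^2-\varphi_s)=n-\tr_\omega\omega_s$, Lemma \ref{green} gives
\begin{equation}\label{avb}
\avg_{B_r}\tr_\omega\omega_s\leqslant C\qquad\text{and}\qquad\avg_{B_r}|\varphi_s|\leqslant Cr^2.
\end{equation}
Thus $s\mapsto\avg_{B_r}\varphi_s$ is bounded by $Cr^2$ on an interval of length $2r^2$. At some $s$ in this interval, its second derivative is at most $Cr^{-2}$. By \eqref{kprop}, this says that
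\begin{equation}\label{avx}
\avg_{B_r}|\xi|^2_{\omega_s}\leqslant Cr^{-2}.
\end{equation}
Apply Hadamard's inequality to $\omega_s$ in an $\omega$-unitary frame containing $\xi/|\xi|_\omega$. Since $\omega_s^n\geqslant\omega^n$, we get
\[
|\xi|^2_\omega\leqslant|\xi|^2_{\omega_s}\,(\tr_\omega\omega_s)^{n-1}.
\]
By \eqref{avb}, \eqref{avx} and H\"older's inequality, $\avg_{B_r}|\xi|_\omega^{2/n}\leqslant Cr^{-2/n}$. But $|\xi|_\omega^{2/n}$ is subharmonic by \eqref{bochner}. Letting $r\to\infty$ in Theorem \ref{std}(c) gives $\xi=0$, a contradiction.

Therefore every large $c$ is a value of $m$, say $c=m(z)$. Let $r\geqslant1$ be so large that $z\in B_r$. For a constant $C_2$ independent of $c$ and $r$, the function $v=C_2r^2-w-\psi_c$ is non-negative on $B_{4r}$, and $v(z)\leqslant2C_2r^2$. By Lemma \ref{kis},
\[
\Delta v=n-\tr_\omega\big(\bar\omega+\dd\psi_c\big)\leqslant n-(c-C_0)\mu_{E_+}.
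\]
Lemma \ref{green} gives
\[
\limsup_{r\to\infty}r^{-2}N_{E_+}(r)\leqslant\frac{C}{c-C_0},
\]
with $C$ independent of $c$. Letting $c\to\infty$, we obtain $N_{E_+}(r)=o(r^2)$. The same argument, with $s\leqslant0$ and $c\to-\infty$, applies to $E_-$.
\end{proof}

\section{Non-existence}\label{Non}

In this section, we combine the estimates above. We begin with the consequences of condition (4) in Theorem \ref{general}.

Let $\Phi:U\to\CC^N$ be a finite algebraic immersion, and put $\sigma=1+\log(1+|\Phi|^2)$. Since $\Phi$ is finite, every regular function on $U$ is bounded by $e^{C\sigma}$ for some $C$. As $\pi$ and the action are algebraic, it follows that
\begin{equation}\label{sig1}
\tau\leqslant C\sigma\qquad\text{and}\qquad\sigma(e^\zeta z)\leqslant C(\sigma(z)+|s|).
\end{equation}
We also have
\begin{equation}\label{sig2}
(\dd\sigma)^n\geqslant e^{-C\sigma}|\Omega\wedge\bar\Omega|\qquad\text{and}\qquad\int_{\{\sigma\leqslant R\}}|\Omega\wedge\bar\Omega|\leqslant CR^n.
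\end{equation}
The first inequality follows from the Nullstellensatz, because the regular functions $d\Phi_{i_1}\wedge\cdots\wedge d\Phi_{i_n}/\Omega$ have no common zero. The second holds because $\Omega$ has at most simple poles on a normal crossing compactification of $U$.

\begin{lem}\label{dom}
Assume that $\omega\geqslant c\,\dd\sigma$. Then $\sigma\leqslant C(1+r)^2$, the form $\omega^n$ is a constant multiple of $\Omega\wedge\bar\Omega$, and $|\xi|^2\leqslant C\sigma^\ell$.
\end{lem}
\begin{proof}
We have $\sigma\geqslant1$ and $0\leqslant\Delta\sigma\leqslant C$. Theorem \ref{std}(c) and Lemma \ref{green}, applied with base point $z$, give
\begin{equation}\label{harn}
\sup_{B(z,\rho)}\sigma\leqslant C(\sigma(z)+\rho^2).
\end{equation}
In particular $\sigma\leqslant C(1+r)^2$.

Write $\omega^n=e^H|\Omega\wedge\bar\Omega|$. Then $H$ is pluriharmonic, and $H\geqslant-C(1+r)^2$ by \eqref{sig2}. By Theorem \ref{std}(b), $|\nabla H|\leqslant C(1+r)$.

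Suppose that $H$ is not constant. By Theorem \ref{std}(b) again, there is $\varepsilon>0$ such that, for every large $r$, some $z\in\overline{B_r}$ has $H(z)\leqslant-2\varepsilon r$. Then $H\leqslant-\varepsilon r$ on $B(z,\delta)$, for some $\delta>0$ independent of $r$. By \eqref{sig2},
\[
V(z,\delta)\leqslant Ce^{-\varepsilon r}r^{2n}.
\]
This contradicts the bound $V(z,\delta)\geqslant C^{-1}r^{-2n}$ from Theorem \ref{std}(a). So $H$ is constant.

Finally, apply Lemma \ref{schwarz} with $\rho^2=\sigma(z)$. By \eqref{sig1} and \eqref{harn}, we can take $R=C\sigma(z)$. Together with \eqref{xiOm}, this gives $|\xi|^2(z)\leqslant C\sigma(z)^\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We show that (4) implies (3), that (3) implies (2), that (2) implies (1), and that (1) is impossible.

Assume (4). By Lemma \ref{dom} and \eqref{sig1},
\[
|\xi|^2(e^\zeta z)\leqslant C\sigma(z)e^{|s|/4}.
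\]
Lemma \ref{pot} provides a function $w$ with $|w|\leqslant C\sigma\leqslant C(1+r)^2$. By Lemma \ref{dom}, $\omega^n$ is a constant multiple of $\Omega\wedge\bar\Omega$, so it is $\CC^*$-invariant. Proposition \ref{border} gives $N_E(r)=o(r^2)$, and Lemma \ref{smt} gives $\sup_{B_r}\tau=o(r^2)$. Since $\ell=1$, this is (3).

Assume (3). By \eqref{xiOm} and Lemma \ref{schwarz},
\[
\sup_{B_r}|\xi|^2\leqslant Cr^{-2(n-1)}\Big(\sup_{B_{2r}}\tau\Big)^{n-1+\ell}=o(r^2),
\]
which is (2). By Proposition \ref{killing}, (2) implies (1).

Assume (1). By Lemma \ref{ham} and Theorem \ref{area}, $N_E(r)=o(r)$. By Lemma \ref{smt}, $\sup_{B_r}\tau=o(r)$. Since $\ell\leqslant n-1$, Lemma \ref{schwarz} gives
\[
\sup_{B_r}|\pi^*\Omega_Y|^2\leqslant C\Big(r^{-1}\sup_{B_{2r}}\tau\Big)^{2(n-1)}\longrightarrow0.
\]
Hence $\pi^*\Omega_Y=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
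In each case, we find an admissible pair $(Y,F)$ such that $U$ is an equivariant finite \'etale cover of $X\setminus D$, with $\ell=1$ in cases (I) and (II).

This suffices. Indeed, a complete Ricci-flat K\"ahler metric on $X\setminus D$ lifts to one on $U$. Since $D$ is ample, a multiple of it embeds $X\setminus D$ as a closed subvariety of some $\CC^N$, and the Fubini-Study form pulls back to a K\"ahler form on $X$. So (a) and (b) follow from parts (4) and (1) of Theorem \ref{general}.

\emph{Case} (I). Let $h_1$ and $h_2$ be the hyperplane classes of the two factors, and $e$ be the exceptional divisor. The class $h_1+h_2-e$ is base point free and relatively ample. Hence
\[
-K_X=(h_1+h_2-e)+(n-1)h_1+h_2
\]
is ample. The components of $D$ have classes $h_2-e$, $h_2$ and $nh_1$, so $D\in|-K_X|$.

Let $x$ be the coordinate on $\PP^1$ and $f$ be the equation of $H$. After the strict transforms of $\{x=0\}$ and $\{x=\infty\}$ are removed, the blow-up is $\{xy=f\}$. Thus $X\setminus D=U$, with $\bar Y=\PP^{n-1}$, $D_Y=Z$ and $\bar F=H$. Here $\bar F$ is ample and $\ell=1$. Moreover $H^1(Y,\RR)=0$, since $Z$ is irreducible for $n\geqslant3$.

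\emph{Case} (II). The affine hypersurface $\{G(z,xy)=1\}\subset\CC^{n+1}$ is an \'etale cover of $\PP^n\setminus D$ of degree $n+1$. It equals $U$ for
\[
Y=\{G(z,v)=1\}\subset\CC^n,\qquad f=v.
\]
Both $G(z,v)$ and $G(z,0)$ have an isolated critical point at the origin. So $Y$ is the Milnor fiber of an isolated singularity of dimension $n-1\geqslant2$, and it is simply connected.

Consider the closure $\{G=z_0^{n+1}\}$ of $Y$ in $\PP(1,\dots,1,2)$, where $v$ has weight $2$. Away from the vertex, it is smooth and $\{z_0v=0\}$ has simple normal crossings on it. The residue form $\Omega_Y$ has a simple pole along $\{z_0=0\}$.

For odd $n$, the closure misses the vertex, and we take it as $\bar Y$. For even $n$, the vertex is a point of type $\CC^{n-1}/\{\pm1\}$, which lies on $\{z_0=0\}$ but not on $\{v=0\}$. We blow it up to obtain $\bar Y$. Along the exceptional divisor, $\Omega_Y$ has order $\frac{n-2}2-1\geqslant0$. In both cases, the boundary supports an ample divisor, $\ell=1$, and $\bar F=\{v=0\}$ is big.

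\emph{Case} (III). Put $z_{n-1}=1$ and $v=xy-q(z)$. Then $X\setminus D=U$, where $Y=(\CC^*)^{n-1}$ has coordinates $(z_1,\dots,z_{n-2},v)$ and $f=v+q(z)$.

Let $\bar Y$ be the blow-up of $\PP(1,\dots,1,2)$ at the vertex. Let $D_Y$ be its toric boundary and $\Omega_Y$ be the invariant volume form. The divisor $\bar F=\{v+q=0\}\cong\PP^{n-2}$ is big. It meets $D_Y$ along the coordinate hyperplanes and along $\{q=0\}$, which have simple normal crossings for general $q$. Small loops in $F$ around these divisors generate $H_1(Y,\RR)$, so (A4) holds. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKL} \textit{M.~Anderson}, \textit{P.~Kronheimer} and \textit{C.~LeBrun}, Complete Ricci-flat K\"ahler manifolds of infinite topological type, Comm. Math. Phys., \textbf{125} (1989), 637--642.

\bibitem{BG} \textit{O.~Biquard} and \textit{H.~Guenancia}, Degenerating K\"ahler-Einstein cones, locally symmetric cusps, and the Tian-Yau metric, Invent. Math., \textbf{230} (2022), 1101--1163.

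\bibitem{Cao} \textit{H.~D.~Cao}, Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds, Invent. Math., \textbf{81} (1985), 359--372.

\bibitem{CGr} \textit{J.~Carlson} and \textit{P.~Griffiths}, A defect relation for equidimensional holomorphic mappings between algebraic varieties, Ann. of Math., \textbf{95} (1972), 557--584.

\bibitem{CCM} \textit{J.~Cheeger}, \textit{T.~Colding} and \textit{W.~Minicozzi}, Linear growth harmonic functions on complete manifolds with nonnegative Ricci curvature, Geom. Funct. Anal., \textbf{5} (1995), 948--954.

\bibitem{CW} \textit{X.~X.~Chen} and \textit{Y.~Q.~Wang}, Bessel functions, heat kernel and the conical K\"ahler-Ricci flow, J. Funct. Anal., \textbf{269} (2015), 551--632.

\bibitem{CY} \textit{S.~Y.~Cheng} and \textit{S.~T.~Yau}, Differential equations on Riemannian manifolds and their geometric applications, Comm. Pure Appl. Math., \textbf{28} (1975), 333--354.

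\bibitem{CFT} \textit{T.~Collins}, \textit{B.~Firester} and \textit{F.~Tong}, Homogeneous optimal transport maps between oblique cones, arXiv:2511.01692.

\bibitem{CGu} \textit{T.~Collins} and \textit{H.~Guenancia}, Log Calabi-Yau manifolds: holomorphic tensors, stability and universal cover, arXiv:2509.07508.

\bibitem{CL} \textit{T.~Collins} and \textit{Y.~Li}, Complete Calabi-Yau metrics in the complement of two divisors, Duke Math. J., \textbf{173} (2024), 3559--3604.

\bibitem{CTY} \textit{T.~Collins}, \textit{F.~Tong} and \textit{S.~T.~Yau}, A free boundary Monge-Amp\`ere equation and applications to complete Calabi-Yau metrics, arXiv:2402.10111.

\bibitem{DL} \textit{E.~Di Nezza} and \textit{C.~H.~Lu}, Uniqueness and short time regularity of the weak K\"ahler-Ricci flow, Adv. Math., \textbf{305} (2017), 953--993.

\bibitem{Don} \textit{S.~K.~Donaldson}, K\"ahler metrics with cone singularities along a divisor, Essays in mathematics and its applications, Springer, (2012), 49--79.

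\bibitem{GYZ} \textit{P.~Gao}, \textit{S.~T.~Yau} and \textit{W.~B.~Zhou}, Nonexistence for complete K\"ahler Einstein metrics on some noncompact manifolds, arXiv:1603.09135.

\bibitem{GMSY} \textit{J.~Gauntlett}, \textit{D.~Martelli}, \textit{J.~Sparks} and \textit{S.~T.~Yau}, Obstructions to the existence of Sasaki-Einstein metrics, Comm. Math. Phys., \textbf{273} (2007), 803--827.

\bibitem{GZ} \textit{V.~Guedj} and \textit{A.~Zeriahi}, Regularizing properties of the twisted K\"ahler-Ricci flow, J. Reine Angew. Math., \textbf{729} (2017), 275--304.

\bibitem{HS} \textit{W.~Hebisch} and \textit{L.~Saloff-Coste}, On the relation between elliptic and parabolic Harnack inequalities, Ann. Inst. Fourier, \textbf{51} (2001), 1437--1481.

\bibitem{Hein} \textit{H.~J.~Hein}, Gravitational instantons from rational elliptic surfaces, J. Amer. Math. Soc., \textbf{25} (2012), 355--393.

\bibitem{JMR} \textit{T.~Jeffres}, \textit{R.~Mazzeo} and \textit{Y.~Rubinstein}, K\"ahler-Einstein metrics with edge singularities, Ann. of Math., \textbf{183} (2016), 95--176.

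\bibitem{Kis} \textit{C.~O.~Kiselman}, The partial Legendre transformation for plurisubharmonic functions, Invent. Math., \textbf{49} (1978), 137--148.

\bibitem{LS} \textit{P.~Li} and \textit{R.~Schoen}, $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds, Acta Math., \textbf{153} (1984), 279--301.

\bibitem{LY} \textit{P.~Li} and \textit{S.~T.~Yau}, On the parabolic kernel of the Schr\"odinger operator, Acta Math., \textbf{156} (1986), 153--201.

\bibitem{LZZ} \textit{J.~W.~Liu}, \textit{S.~Y.~Zhang} and \textit{X.~Zhang}, Regularizing property of the twisted conical K\"ahler-Ricci flow, arXiv preprint, June 2024.

\bibitem{LZ} \textit{J.~W.~Liu} and \textit{X.~Zhang}, Conical K\"ahler-Ricci flow on Fano manifolds, Adv. Math., \textbf{307} (2017), 1324--1371.

\bibitem{OV} \textit{H.~Ooguri} and \textit{C.~Vafa}, Summing up Dirichlet instantons, Phys. Rev. Lett., \textbf{77} (1996), 3296--3298.

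\bibitem{Sakai} \textit{F.~Sakai}, Degeneracy of holomorphic maps with ramification, Invent. Math., \textbf{26} (1974), 213--229.

\bibitem{SC} \textit{L.~Saloff-Coste}, Aspects of Sobolev-type inequalities, Cambridge University Press, (2002).

\bibitem{Shen} \textit{L.~M.~Shen}, Maximal time existence of unnormalized conical K\"ahler-Ricci flow, J. Reine Angew. Math., \textbf{760} (2020), 169--193.

\bibitem{Song} \textit{Y.~Song}, Tian-Yau-type metrics from K3 divisors with ADE contractions, arXiv:2611.34583.

\bibitem{TY} \textit{G.~Tian} and \textit{S.~T.~Yau}, Complete K\"ahler manifolds with zero Ricci curvature I, J. Amer. Math. Soc., \textbf{3} (1990), 579--609.

\bibitem{Wang} \textit{Y.~Q.~Wang}, Smooth approximations of the conical K\"ahler-Ricci flows, Math. Ann., \textbf{365} (2016), 835--856.

\bibitem{YauS} \textit{S.~T.~Yau}, A general Schwarz lemma for K\"ahler manifolds, Amer. J. Math., \textbf{100} (1978), 197--203.

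\bibitem{YauICM} \textit{S.~T.~Yau}, The role of partial differential equations in differential geometry, Proceedings of the International Congress of Mathematicians (Helsinki, 1978), 237--250.

\end{thebibliography}
\end{document}
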